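\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref,mathpazo}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\def\p{\partial}
\def\e{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}

\begin{document}

\title[Polynomial Vector Fields of Bounded Degree]
{Polynomial Vector Fields of Bounded Degree:\\ Local Density and the Count of Invariant Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{polynomial vector fields, orbital equivalence, normally hyperbolic invariant manifolds, averaging theory, Hilbert's sixteenth problem}
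\subjclass[2020]{34C07, 34C29, 34C45, 37C10, 37D10}

\begin{abstract}
We prove a Weierstrass theorem in which the degree does not depend on the accuracy. In dimension $n\geq3$, every smooth vector field without equilibria on a compact set has a $C^1$-neighborhood in which the polynomial vector fields of one fixed degree are $C^r$-dense, up to smooth orbital equivalence. Vector fields with nonresonant equilibria are also limits of polynomial ones of bounded degree. As an application, a single degree suffices to approximate all periodic systems in the standard form of averaging theory in a given dimension. We also determine for which closed hypersurfaces of $\R^n$, $n\geq 3$, the analogue of Hilbert's sixteenth problem has a finite answer. The maximal number of attracting normally hyperbolic invariant copies of a hypersurface for polynomial vector fields of degree $m$ is of order $m^n$ if its Euler characteristic is nonzero, and is infinite for large $m$ if it is zero.
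\end{abstract}

\maketitle

\section{Introduction and statement of results}

The degree of a polynomial vector field bounds the number of its isolated equilibria, and much of the qualitative theory of differential equations has grown from the hope that it bounds other features of the phase portrait as well. In the plane, this hope is expressed by the second part of Hilbert's sixteenth problem, which asks about the maximal number $H(m)$ of limit cycles in degree $m$. A proof that $H(m)$ is finite was recently announced in \cite{OAI26}; see \cite{Lun26} for lower bounds.

In higher dimensions the degree does not bound the number of limit cycles. Novaes and Pereira \cite{NP25} therefore proposed to count invariant tori of codimension one. In \cite{NP26} they proved an averaging principle for normally hyperbolic tori and deduced that the maximal number of such tori in $\R^n$ grows at least like $m^n$. They also showed that in higher codimension the number is unbounded, and left open whether it is finite in codimension one.

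Behind this question lies a more general one: \emph{which features of a flow does the degree control?} In this paper we show that, in dimension at least three and away from equilibria, it imposes no local restriction at all on the robust features of a smooth flow. We first state this precisely, and then draw the consequences for averaging theory and for the counting problem.

\subsection{Approximation with bounded degree}
By the theorem of Weierstrass, every smooth vector field is a limit of polynomial ones, whose degrees in general tend to infinity. A phase portrait, however, is not affected by changes of coordinates or of time. Accordingly, let $\cP_m$ be the set of all vector fields on $\R^n$ of the form
\[
\rho\,\Phi^*X=\rho\cdot(D\Phi)^{-1}\,X\circ\Phi,
\]
where $X$ is a polynomial vector field of degree at most $m$, $\Phi$ is a smooth orientation-preserving diffeomorphism of $\R^n$, and $\rho$ is a smooth positive function. The phase portraits in $\cP_m$ form a family with finitely many parameters, namely the coefficients of $X$.

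An equilibrium with eigenvalues $\lambda_1,\dots,\lambda_n$ is \emph{nonresonant} if there is no relation $\lambda_i=\sum_jk_j\lambda_j$ with integers $k_j\geq0$ and $\sum_jk_j\geq2$. Such an equilibrium is hyperbolic, and a generic smooth vector field has no others. Our main result is the following.

\begin{mtheorem}\label{thm:A}
Let $n\geq3$, let $K\subset\R^n$ be compact, and let $W$ be a smooth vector field on $\R^n$.
\begin{enumerate}[label=$(\roman*)$]
\item If $W$ has no equilibria in $K$, then $W$ has a $C^1$-neighborhood $\mathcal U$ with the following property. For each $r\geq1$ there is $m$ such that
\begin{equation}\label{eq:main}
\inf_{Z\in\cP_m}\|Z-\widetilde W\|_{C^r(K)}=0
\end{equation}
for every smooth vector field $\widetilde W\in\mathcal U$.
\item If all equilibria of $W$ in $K$ are nonresonant, then for each $r\geq1$ there is $m$ such that \eqref{eq:main} holds with $\widetilde W=W$.
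\end{enumerate}
\end{mtheorem}

Thus, in case $(i)$, any $C^r$-robust feature of the phase portrait on $K$ that occurs for some smooth field in $\mathcal U$, however intricate, occurs for a polynomial field of degree at most $m$. The degree is not made explicit by the proof, and the coefficients of $X$ degenerate as the accuracy improves.

\begin{remark}
Some hypothesis on the equilibria is needed: if $W$ has infinitely many hyperbolic equilibria in the interior of $K$, then \eqref{eq:main} contradicts B\'ezout's theorem. As for the dimension, if $(i)$ held for $n=2$, then applying it to a rotation of an annulus would give $H(m)=\infty$ for some $m$. Hence the theorem announced in \cite{OAI26}, which we do not use, implies that $n\geq3$ cannot be weakened.
\end{remark}

Two lines of earlier work are close to Theorem~\ref{thm:A}. The first concerns universal formulas. Rubel \cite{Rub81} and Boshernitzan \cite{Bos86} found algebraic differential equations whose solutions are dense among continuous functions. Yarotsky \cite{Yar21} showed that formulas of fixed size in $\sin$ and $\arcsin$ are dense, and \cite{LYZ26} contains related results in Sobolev norms. Lemma~\ref{lem:formula} below is a variant of these theorems and uses their idea of storing a table of values in one real number. They concern functions, whereas here a whole flow must be approximated, with no spare variables.

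The second line concerns universal dynamics. Turaev \cite{Tur15} and Berger, Gourmelon and Helfter \cite{BGH} obtained arbitrary diffeomorphisms as renormalized iterates of maps close to the identity, or as limits of such iterates. Infinitely many attracting invariant circles are known to occur generically in certain Newhouse domains \cite{GSS06,Tom26}. These results perturb within infinite-dimensional spaces of maps and describe return maps to small domains. Theorem~\ref{thm:A} uses finitely many parameters and controls the flow on all of $K$, which need not admit a cross-section.

\subsection{A universal degree for the method of averaging}
Let $\mathbb B$ be the closed unit ball of $\R^{n-1}$. We identify $\cc^1\times\mathbb B$ with a solid torus in $\R^n$ through
\[
(\theta,\xi)\mapsto\big((2+\xi_1)\cos\theta,\,(2+\xi_1)\sin\theta,\,\xi_2,\dots,\xi_{n-1}\big).
\]
The method of averaging \cite{SVM07} studies systems in the standard form
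\begin{equation}\label{eq:standard}
\dot\theta=1,\qquad\dot\xi=\e F(\theta,\xi,\e),
\end{equation}
where $F$ is smooth and $2\pi$-periodic in $\theta$. In \cite{NP25,NP26}, a polynomial guiding system of degree $q$ is lifted to a polynomial system of degree $2q+2$ with one more dimension. The next result removes any dependence on the guiding system.

Throughout the paper, normal hyperbolicity is meant in the sense of Fenichel (Definition~\ref{def:NH}), called \emph{relative} in \cite{NP26}. Two subsets of $\R^n$ are called \emph{isotopic} if an orientation-preserving $C^1$ diffeomorphism of $\R^n$ takes one onto the other.

\begin{mtheorem}\label{thm:B}
Let $n\geq3$ and $r\geq1$. There is $m=m(n,r)$ such that, for every $F$ and every sufficiently small $\e$, system \eqref{eq:standard} is a limit in $C^r(\cc^1\times\mathbb B)$ of elements of $\cP_m$.

In particular, let $M_1,\dots,M_k\subset\operatorname{int}\mathbb B$ be disjoint attracting $r_H$-normally hyperbolic invariant manifolds of an arbitrary smooth system $\dot\xi=f(\xi)$. Then some polynomial vector field on $\R^n$ of degree at most $m(n,1)$ has $k$ disjoint attracting $r_H$-normally hyperbolic invariant manifolds whose union is isotopic to $\cc^1\times(M_1\cup\dots\cup M_k)$.
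\end{mtheorem}

\subsection{Occurrence of normally hyperbolic invariant manifolds in polynomial systems}
Let $M\subset\R^n$ be a smooth closed connected submanifold with $1\leq\dim M\leq n-1$. Denote by $\cN^M_{r_H}(m)$ the supremum, over all polynomial vector fields of degree at most $m$, of the number of pairwise disjoint attracting $r_H$-normally hyperbolic invariant manifolds isotopic to $M$.

\begin{mtheorem}\label{thm:C}
Let $n\geq3$ and $r_H\geq1$.
\begin{enumerate}[label=$(\roman*)$]
\item If $\chi(M)\neq0$, there is $c>0$ such that, for all large $m$,
\[
c\,m^n\leq\cN^M_{r_H}(m)\leq m(2m-1)^{n-1}.
\]
\item If $\chi(M)=0$ and $M$ has a nowhere vanishing normal vector field, there is $m_0$, depending only on $M$, such that $\cN^M_{r_H}(m)=\infty$ for all $m\geq m_0$.
\end{enumerate}
\end{mtheorem}

Part $(i)$ is elementary, and the substance lies in part $(ii)$. Every closed hypersurface of $\R^n$ has a nowhere vanishing normal field, so the problem in codimension one is settled for every topological type.

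\begin{corollary}\label{cor:main}
Let $M$ be a closed connected hypersurface of $\R^n$, $n\geq3$. Then $\cN^M_{r_H}(m)$ is finite for all $m$ if and only if $\chi(M)\neq0$. In particular, it is infinite for large $m$ if $M$ is a torus, and for every $M$ if $n$ is even.
\end{corollary}

For instance, polynomial vector fields of a fixed degree in $\R^4$ can have any number of attracting invariant $3$-spheres, although the $3$-sphere carries no flow with a global cross-section. For tori, Corollary~\ref{cor:main} shows that the maximal number of isolated invariant tori introduced in \cite{NP25} is infinite for large degrees. Since our construction changes time, we make no claim about the absolute form of normal hyperbolicity that is also considered in \cite{NP26}.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} fixes notation and recalls normal hyperbolicity. In Section~\ref{sec:words} we approximate diffeomorphisms, to any accuracy, by compositions of a bounded number of flows of rational vector fields of bounded degree. Section~\ref{sec:layers} inserts such compositions into a polynomial flow, inside thin layers around parallel hyperplanes. The main difficulty there is that the flow is tangent to the hyperplanes somewhere, and it is overcome by repeated averaging. Theorem~\ref{thm:A} is proved in Section~\ref{sec:proofA}, and Theorems~\ref{thm:B} and~\ref{thm:C} in Section~\ref{sec:proofBC}.

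\section{Notation and normal hyperbolicity}\label{sec:prelim}

Smooth means $C^\infty$. Convergence in $C^N$ means uniform convergence on compact sets of the derivatives up to order $N$. We regard vector fields as derivations, so that $Vf$ is the derivative of the function $f$ along $V$. We write $e^V$ for the time-one map of $V$, and $[f,g]=fgf^{-1}g^{-1}$ for diffeomorphisms $f,g$. Composition and inversion of diffeomorphisms of $\R^n$ are continuous in $C^N$ for $N\geq1$, and so is the dependence of a flow on its vector field.

We shall use two elementary facts.
\begin{enumerate}[label=$(F_\arabic*)$]
\item\label{F1} If $0$ is a regular value of a smooth function $\lambda$, then division by $\lambda$ maps smooth functions vanishing on $\{\lambda=0\}$ to smooth functions, continuously from $C^{N+1}$ to $C^N$. This is Hadamard's lemma.
\item\label{F2} Let $\vartheta(v)$ be either $\frac12+\frac1\pi\arctan v$ or $\frac12\big(1+v/\sqrt{1+v^2}\big)$, and let $u_+=\max(u,0)$. Then $u^{N+1}\vartheta(u/\nu)\to u_+^{N+1}$ in $C^N$ as $\nu\to0^+$. Indeed, for $v\neq0$ the $i$-th derivative of $\vartheta-\mathbf 1_{(0,\infty)}$ is $O(|v|^{-1-i})$. By Leibniz's rule, the $i$-th derivative of the error is therefore $O(\nu|u|^{N-i})$.
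\end{enumerate}

Let $M$ be a compact connected $C^1$ manifold, invariant under a smooth flow $\phi^s$. For $x\in M$, let $B_s(x)$ be the map induced by $D\phi^s(x)$ on the normal space $\R^n/T_xM$.

\begin{definition}\label{def:NH}
$M$ is \textbf{attracting and $r_H$-normally hyperbolic} if there is $T>0$ such that, for all $x\in M$,
\[
\|B_T(x)\|<1\qquad\text{and}\qquad\|B_T(x)\|\,\big\|(D\phi^T(x)|_{T_xM})^{-1}\big\|^{r_H}<1.
\]
\end{definition}

Equivalently \cite{Sch98}, for each ergodic measure on $M$ the largest normal Lyapunov exponent is negative and smaller than $r_H$ times the smallest tangential one. A change of time multiplies all exponents of a given measure by the same positive number. Hence the property is invariant under $X\mapsto\rho\,\Phi^*X$.

\begin{theorem}[\cite{Fen71,HPS77}]\label{thm:fenichel}
If $M$ is attracting and $r_H$-normally hyperbolic, then it attracts a neighborhood of itself. Every smooth vector field that is sufficiently $C^1$-close near $M$ has an attracting $r_H$-normally hyperbolic invariant manifold that is $C^1$-close to $M$.
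\end{theorem}

\section{Compositions of boundedly many flows}\label{sec:words}

From now on $n\geq3$, and points of $\R^n$ are written $x=(t,y)\in\R\times\R^{n-1}$. A vector field $V$ is \emph{horizontal} if $Vt=0$, and a diffeomorphism is \emph{horizontal} if it preserves $t$. We also write $x=(p,q,z)$, where $p$ and $q$ are two of the coordinates of $y$ and $z$ collects all the others, including $t$.

A function or vector field is \emph{rational of degree at most $L$} if it is a quotient of polynomials of degree at most $L$ with an everywhere positive denominator.

\begin{definition}
A \textbf{word of complexity $L$} is a composition of at most $L$ time-one maps of bounded horizontal rational vector fields of degree at most $L$. A set of diffeomorphisms is \textbf{attainable} if, for every $N$, there is $L$ such that the set lies in the $C^N$-closure of the words of complexity $L$.
\end{definition}

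Finite unions, products and inverses of attainable sets are attainable. If, for each $N$, a set lies in the $C^N$-closure of some attainable set, then it is attainable. Conjugation by horizontal affine maps preserves complexity; in particular, the roles of $p$ and $q$ can be exchanged.

Every horizontal rational field $V$ is the $C^\infty$-limit of the bounded fields $V/(1+\nu|V|^2)$ as $\nu\to0^+$. Hence $e^V$ is a limit of words of bounded complexity on every compact set on which it is defined. In particular, translations in $p$ and $q$, positive rescalings of $p$ and $q$, and rotations of the $(p,q)$-plane are attainable.

\subsection{Shears}
Shears are a classical tool for approximating diffeomorphisms \cite{AL92,Tur15}. The point here is to bound their number and their complexity. For smooth functions $\varphi$ and $\psi$, put
\[
S_\varphi(p,q,z)=(p+\varphi(q,z),q,z),\qquad T_\psi(p,q,z)=(p,q+\psi(p,z),z).
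\]
A set of functions $\varphi(q,z)$ is called \emph{attainable} if the corresponding set of shears $S_\varphi$ is. Polynomials of bounded degree are attainable. Attainability is preserved by linear combinations with boundedly many terms, by affine substitutions in $q$, and by limits.

\begin{lemma}\label{lem:read}
Let $V$ be a horizontal polynomial vector field and let $g$ range over an attainable set. Then the functions $\varphi(q,z)=\big((g^*V)p\big)(0,q,z)$ form an attainable set.
\end{lemma}
\begin{proof}
By taking a limit, it suffices to treat bounded rational fields $V$ of bounded degree. Let $A_\kappa(p,q,z)=(\kappa p,q,z)$. The diffeomorphism $A_\kappa^{-1}g^{-1}e^{\kappa V}gA_\kappa$ is the time-one map of $\kappa A_\kappa^*(g^*V)$. As $\kappa\to0^+$, this field converges in $C^\infty$ to $\varphi\,\p_p$, whose time-one map is $S_\varphi$.
\end{proof}

\begin{lemma}\label{lem:operations}
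If $\varphi,\varphi_1,\varphi_2$ range over an attainable set, then so do $\sin\varphi$, $\arctan\varphi$ and $\varphi_1\varphi_2$.
\end{lemma}
\begin{proof}
We first show that $\sin q$ and $\arctan q$ are attainable. Let $g=(P,Q,z)$ be the time-one map of $(p^2+q^2)(p\p_q-q\p_p)$. It preserves area in the $(p,q)$-plane, so $(g^*\p_p)p=\p Q/\p q$. Since $Q(0,q)=q\cos q^2$, Lemma~\ref{lem:read} shows that $\cos q^2-2q^2\sin q^2$ is attainable. Substitute $A+q/(2A)$ for $q$, divide by $-2A^2$, and let $A\to\infty$ with $A^2\in2\pi\Z$. The limit is $\sin q$.

The time-one map of $A\big(\p_q-(1+q^2)^{-1}\p_p\big)$, followed by the translation of $q$ by $-A$, is the shear by $\arctan q-\arctan(q+A)$. Letting $A\to\infty$ shows that $\arctan q$ is attainable.

Now let $\psi$ be one of the functions $\sin$, $\arctan$, $v\mapsto v^2$. Then $\psi$ is attainable, and so is $\psi'$, as a limit of difference quotients. Apply Lemma~\ref{lem:read} to $g=T_{\pm\psi}S_\varphi$ with $V=q\p_p$, and to $g=T_{\pm\psi'}S_\varphi$ with $V=q^2\p_q$. This gives the attainable functions
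\[
f_\pm=\big(q\pm\psi(\varphi)\big)\big(1\pm\varphi_q\,\psi'(\varphi)\big),\qquad h_\pm=-\varphi_q\,\big(q\pm\psi'(\varphi)\big)^2,
\]
where $\varphi_q=\p\varphi/\p q$. Since
\[
\tfrac12(f_+-f_-)+\tfrac14(h_+-h_-)=\psi(\varphi),
\]
the functions $\psi\circ\varphi$ are attainable. Products are obtained from squares by polarization.
\end{proof}

Let $\mathcal E_s$ be the set of functions of $\xi=(q,z)\in\R^{n-1}$ that are obtained from the coordinates and from real constants by at most $s$ of the operations $+$, $\times$, $\sin$, $\arctan$. By Lemma~\ref{lem:operations} and induction, each $\mathcal E_s$ is attainable.

\begin{lemma}\label{lem:formula}
For every $N$ there is $s$ such that $\mathcal E_s$ is $C^N$-dense among smooth functions. Consequently, the set of all shears is attainable.
\end{lemma}
\begin{proof}
Let $\Sigma(v)$ be the multiple of $\int_{-\infty}^v(\frac14-u^2)_+^N\,du$ that equals $1$ for $v\geq\frac12$, and put $\chi(u)=\Sigma(\cos2\pi u)$. Then $\chi$ is of class $C^N$, is supported within distance $\frac13$ of the integers, and satisfies $\chi(u)+\chi(u-\frac12)=1$. The function $\Sigma$ is a sum of polynomial multiples of $(v+\frac12)_+^{N+1}$ and $(v-\frac12)_+^{N+1}$. By \ref{F2}, it is a $C^N$-limit of formulas of bounded size.

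Fix a smooth function $\varphi$ and a compact set. For $\e>0$ and $a\in\{0,\frac12\}^{n-1}$, let $\chi_a(\xi)=\prod_i\chi(\xi_i/\e-a_i)$. These functions sum to $1$. The support of $\chi_a$ consists of disjoint cubes with centers $\e(j+a)$, $j\in\Z^{n-1}$, and we let $j(\xi)$ be the index of the cube containing $\xi$. Let $P_{a,j}$ be the Taylor polynomial of degree $N$ of $\varphi$ at $\e(j+a)$. By Leibniz's rule,
\[
\varphi-\sum_a\chi_a(\xi)\,P_{a,j(\xi)}(\xi)=O(\e)\quad\text{in }C^N.
\]
Fix $\e$ and expand the polynomials $P_{a,j}$ in monomials. The number of pairs formed by an $a$ and a monomial depends only on $n$ and $N$. It therefore suffices to approximate $\chi_a(\xi)\,c_{j(\xi)}$ by formulas of bounded size, where the $c_j$ are arbitrary real numbers and $j$ ranges over a finite set.

Choose an affine function $l$ with integer coefficients that takes distinct positive values on this finite set. Since $e^{\sqrt{-1}}$ is transcendental, the numbers $\cos l(j)$ are linearly independent over $\mathbb Q$. Let $A>\max|c_j|$. By Kronecker's theorem, a real number $\omega$ can be chosen so that $A\sin(\omega\cos l(j))$ is arbitrarily close to $c_j$ for all $j$ at once.

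Finally, as $\nu\to0^+$, the function
\[
J_\nu(u)=u-\frac1\pi\arctan\frac{\sin\pi u\,\cos\pi u}{\nu^2+\cos^2\pi u}
\]
converges in $C^\infty$ to the nearest integer to $u$ on the support of $\chi$. It is a formula of bounded size, because $1/(1+v^2)=\cos^2(\arctan v)$. We first replace the entries of $j(\xi)$ by $J_\nu(\xi_i/\e-a_i)$ with $\nu$ small, and then replace $\Sigma$ by its approximations.
\end{proof}

\subsection{Diffeomorphisms that change one coordinate}
A \emph{line map} is a diffeomorphism of the form $(p,q,z)\mapsto(h(p,z),q,z)$ with $h_p=\p h/\p p>0$.

\begin{lemma}\label{lem:line}
The set of all line maps is attainable.
\end{lemma}
\begin{proof}
We first attain the maps $(p,q,z)\mapsto(p,b(p,z)q,z)$ with $b>0$. Put $\psi=b^{-1/2}-1$. Perform successively the shear $q\mapsto q+\psi/\kappa$, the time-one map $q\mapsto q/(1+\kappa q)$ of $-\kappa q^2\p_q$, and the shear $q\mapsto q-\psi/(\kappa(1+\psi))$. Since $1+\psi>0$, the composition is defined on any given compact set when $\kappa$ is small. It equals
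\[
q\mapsto\frac{q}{(1+\psi)(1+\psi+\kappa q)},
\]
which converges to $q\mapsto bq$ as $\kappa\to0^+$.

Now let $h$ define a line map, and let $h^{-1}$ be its inverse in the first variable. Rescale $q$ by $\kappa$ and apply two shears, obtaining the point with coordinates
\[
Q=\kappa q+h(p,z),\qquad P=p-h^{-1}(Q,z)=-\kappa q/h_p+O(\kappa^2).
\]
Then apply the linear map $(P,Q)\mapsto(Q,-P/\kappa)$. As $\kappa\to0^+$, the composition converges to $(p,q,z)\mapsto(h,q/h_p,z)$. Preceding it by $q\mapsto h_p\,q$ gives the line map.
\end{proof}

Let $\cD$ be the group of compactly supported diffeomorphisms of $\R^n$ that change only the coordinate $p$. Unlike shears and line maps, its elements depend on all $n$ variables.

\begin{proposition}\label{prop:D}
The group $\cD$ is attainable.
\end{proposition}
\begin{proof}
Fix $N$, an element $g\in\cD$, and a compact set $\mathcal K$. For $c\in\R$, let $g_c$ be the diffeomorphism of $(p,z)$-space obtained by freezing $q=c$. For $\mu\in\R$, the map $S_\mu$ is the translation of $p$ by $\mu$.

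\emph{Step 1: a Taylor formula.} We claim that there are smooth positive functions $v_i(c,p,z)$, $1\leq i\leq N$, equal to constants $C_i$ outside a compact set, such that
\[
\Gamma_{c,\delta}=g_c\circ E_1\circ\dots\circ E_N,\qquad E_i=e^{\delta^iv_i\p_p}\circ S_{-C_i\delta^i},
\]
agrees with $g_{c+\delta}$ up to order $N$ in $\delta$ at $\delta=0$. Indeed, suppose that
\[
(g_cE_1\cdots E_{i-1})^{-1}g_{c+\delta}=\id+\delta^iw\,\p_p+O(\delta^{i+1}).
\]
Then $w(c,p,z)$ has compact support, and we take $v_i=w+C_i$ with $C_i$ large.

Since $v_i>0$, we have $e^{\delta^iv_i\p_p}=h^{-1}S_{\delta^i}h$, where $h$ is the line map defined by $\int_0^pdu/v_i(c,u,z)$. Thus $\Gamma_{c,\delta}$ is a product of at most $4N+1$ factors. Each factor is either a line map independent of $\delta$ or a translation.

\emph{Step 2: two families of strips.} Put
\[
\Xi(q,\delta,\mu)=\Gamma_{q-\delta,\delta}\circ S_\mu\circ\Gamma_{q-\delta,\delta}^{-1}.
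\]
This is the identity when $\mu=0$. By Step 1,
\begin{equation}\label{eq:Xi}
\Xi(q,\delta,\mu)\circ\Xi(q,\delta',\mu')=g_qS_{\mu+\mu'}g_q^{-1}+\delta^{N+1}R+\delta'^{\,N+1}R',
\end{equation}
where $R$ and $R'$ are smooth in all variables.

Let $\chi$ be a smooth $1$-periodic function, supported within distance $\frac13$ of the integers, with $\chi(u)+\chi(u-\frac12)=1$. Take $A$ so large that $S_{-A}(\mathcal K)$ misses the support of $g$. For $\e>0$ and $a\in\{0,\frac12\}$, let $\varphi_a(q)=A\chi(q/\e-a)$, and let $\delta_a(q)$ be $q$ minus the nearest point of $\e(\Z+a)$. Let $F_a$ be the diffeomorphism that preserves $q$ and acts on each level of $q$ as $\Xi(q,\delta_a(q),\varphi_a(q))$. It is smooth, because $\varphi_a$ vanishes near the discontinuities of $\delta_a$.

We have $\varphi_0+\varphi_{1/2}=A$, $|\delta_a|\leq\e$ and $\varphi_a^{(i)}=O(\e^{-i})$. Hence \eqref{eq:Xi} gives $F_0F_{1/2}=gS_Ag^{-1}+O(\e)$ in $C^N$. Since $gS_Ag^{-1}S_{-A}=g$ near $\mathcal K$,
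\[
F_0F_{1/2}S_{-A}\to g\quad\text{in }C^N(\mathcal K)\text{ as }\e\to0^+.
\]

\emph{Step 3: realizing $F_a$.} Fix $\e$ and $a$, put $c_j=\e(j+a)$, and consider the disjoint strips $|q-c_j|\leq\e/3$. Suppose that finitely many line maps $h_j$ and a compact set are given. We claim that a product of two shears and one line map agrees with $h_j$ on the part of the $j$-th strip lying in this compact set, for all $j$ at once.

To see this, modify the $h_j$ away from the compact set so that they are the identity for $|p|\geq\varrho$, with $\varrho$ large. The maps $S_{2\varrho j}h_jS_{-2\varrho j}$ then have disjoint open supports; let $H$ be their product. If $\sigma(q)$ is a smooth function equal to $2\varrho j$ on the $j$-th strip, then $S_\sigma^{-1}HS_\sigma$ is the required map.

Also, a translation by a multiple of $(q-c_j)^i$ on the $j$-th strip extends to a single shear. By Step 1, there is therefore a product $\widetilde\Gamma$ of at most $12N+3$ shears and line maps that agrees with $\Gamma_{c_j,q-c_j}$ on arbitrarily large compact parts of the strips. It preserves $q$, so $\widetilde\Gamma S_{\varphi_a}\widetilde\Gamma^{-1}$ is the identity off the strips. Hence this map agrees with $F_a$ on any prescribed compact set. Lemmas~\ref{lem:formula} and~\ref{lem:line} complete the proof.
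\end{proof}

\subsection{Localization}
The vector fields that we insert into a flow will have to vanish where the flow is tangent to the hyperplanes $t=\mathrm{const}$. Fix a polynomial $\lambda$ and an integer $k\geq1$.

A \emph{letter} is a horizontal vector field $Y(s,x)$ depending on a time $s\in\R$, such that:
\begin{itemize}
\item $Y$ is $\lambda^k$ times a rational field in $(s,x)$;
\item $(1+s^2)|Y|$ is bounded;
\item $(1+s^2)|\p_x^\alpha Y|$ is bounded for $x$ in compact sets, for every $\alpha$.
\end{itemize}
The flow of a letter from $s=-\infty$ to $s=+\infty$ is a horizontal diffeomorphism. A \emph{weighted word of complexity $L$} is a composition of at most $L$ such diffeomorphisms, with letters of degree at most $L$. The inverse of a weighted word is a weighted word of the same complexity.

For a compact set $C$, let $\cG(C)$ be the set of horizontal diffeomorphisms $g$ supported in $C$ with $\sup\|Dg-I\|\leq\frac12$.

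\begin{proposition}\label{prop:local}
Let $C\subset\{\lambda\neq0\}$ be compact. For every $N\geq1$ there is $L$ such that $\cG(C)$ lies in the $C^N$-closure of the weighted words of complexity $L$.
\end{proposition}
\begin{proof}
In this proof, a set of $C^N$ diffeomorphisms is called \emph{admissible} if it lies in the $C^N$-closure of the weighted words of some fixed complexity. Products, inverses and closures of admissible sets are admissible.

For $\mu>0$, let $\omega_\mu=\lambda^{2k}/(\lambda^{2k}+\mu)$. As $\mu\to0^+$, this function tends to $1$ in $C^\infty$ on $\{\lambda\neq0\}$. If $V$ is a bounded horizontal rational field, then $e^{\omega_\mu V}$ is the flow of the letter $\omega_\mu V/(\pi(1+s^2))$.

Fix $x_1\in C$. Choose an open set $\Omega\ni x_1$ that is the product of a $t$-interval and a $y$-ball, with $\overline\Omega\subset\{\lambda\neq0\}$.

\emph{Step 1: one compactly supported map.} Choose a closed ball $B\subset\Omega$, with center $x_0$ and radius $\varrho$, that contains $x_1$ in its interior and satisfies $(p_0,q_0)\neq(p_1,q_1)$. Put
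\[
u=\frac{\varrho^2-|x-x_0|^2}{1+|x-x_0|^2},\qquad R=\frac{(p-p_0)\p_q-(q-q_0)\p_p}{1+|x-x_0|^2}.
\]
Both are bounded, and $Ru=0$. Choose $c>0$ such that $a=\exp(c\,u_+^{N+1}R)$ does not fix $x_1$.

Since $u$ is a first integral of $\omega_\mu R$, the letter
\[
\frac{c}{2\pi}\left(\frac1{1+s^2}+\frac{u}{s^2+u^2+\nu^2}\right)u^{N+1}\,\omega_\mu R
\]
has the flow
\[
\exp\Big(\frac c2\Big(1+\frac{u}{\sqrt{u^2+\nu^2}}\Big)u^{N+1}\omega_\mu R\Big).
\]
By \ref{F2}, as $\nu\to0^+$ this converges in $C^N$ to $a_\mu=\exp(c\,u_+^{N+1}\omega_\mu R)$. Thus the maps $a_\mu$ form an admissible set. They are supported in $B$, and $a_\mu\to a$ in $C^N$ as $\mu\to0^+$.

\emph{Step 2: the maps $hah^{-1}$, with $h\in\cD$ supported in $\Omega$, form an admissible set.} Let $B'\subset\Omega$ be a compact neighborhood of $B$. By Proposition~\ref{prop:D}, $h$ is approximated in $C^N(B')$ by words $w$ of bounded complexity. Since $h(\Omega)=\Omega$, we may assume that $w(B')\subset\Omega$.

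Let $A_\kappa$ be the homothety of ratio $\kappa$ in the variable $y$, centered at the center of the ball that defines $\Omega$. Write
\[
w=A_\kappa^{-1}\circ(A_\kappa wA_\kappa^{-1})\circ A_\kappa.
\]
The right-hand side is a composition of boundedly many flows of horizontal rational fields of bounded degree. For $\kappa$ small, the trajectories that it traces from $B'$ stay in a compact subset of $\Omega$. Indeed, the first and last ones are radial segments in $\Omega$, and the others lie in the image under $A_\kappa$ of a fixed compact set. Replace the two linear fields by bounded approximations, and multiply all the fields by $\omega_\mu$ with $\mu$ small. We obtain weighted words $w'$ of bounded complexity that converge to $h$ in $C^N(B')$.

We have no control over $w'$ outside $B'$, but none is needed. The map $w'a_\mu w'^{-1}$ is supported in $w'(B)$, and on a neighborhood of $h(B)$ it converges in $C^N$ to $hah^{-1}$. Hence it converges to $hah^{-1}$ on all of $\R^n$.

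\emph{Step 3: commutators.} Choose an open cube $U$ with $x_1\in U\subset\Omega$ and $a(U)\cap U=\emptyset$. Let $\cD(U)$ consist of the elements of $\cD$ with compact support in $U$. We show that $\cD(U)$ is admissible, using displacement arguments that are standard in the study of diffeomorphism groups (see \cite{BIP08}).

If $g_1,g_2\in\cD(U)$, then $ag_1^{-1}a^{-1}$ commutes with both of them. Therefore
\[
[g_1,g_2]=[[g_1,a],g_2]=(g_1ag_1^{-1})\,a^{-1}\,(g_2ag_2^{-1})\,\big((g_2g_1)a^{-1}(g_2g_1)^{-1}\big).
\]
By Step 2, the set of commutators of $\cD(U)$ is admissible.

Next, let $g=c_1\cdots c_l$ be a product of any number of commutators of $\cD(U)$, all of whose entries are supported in a compact cube $U'\subset U$. Choose $F\in\cD(U)$ such that the sets $F^i(U')$, $0\leq i\leq l$, are pairwise disjoint. Put $D=\prod_{i=0}^{l-1}F^i(c_{i+1}\cdots c_l)F^{-i}$. Then
\[
[F,D]=g^{-1}\prod_{i=1}^lF^ic_iF^{-i}.
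\]
The last product is a single commutator, because its factors have disjoint supports. Hence $g$ is a product of two commutators, and the commutator subgroup of $\cD(U)$ is admissible.

It remains to see that this subgroup is $C^N$-dense in $\cD(U)$. Every element of $\cD(U)$ is joined to the identity by the linear isotopy. It is therefore a limit of products of maps $e^{v\p_p}$, with $v$ compactly supported in $U$. If $\beta$ is compactly supported in $U$ and equals $1$ near the support of $v$, then, in terms of Lie brackets,
\[
2v\,\p_p=[\beta\p_p,\,pv\,\p_p]-[p\beta\,\p_p,\,v\,\p_p].
\]
By the product formulas for the flows of sums and of brackets, $e^{v\p_p}$ is a limit of products of commutators.

\emph{Step 4: fragmentation.} The above applies to each coordinate of $y$ in the role of $p$. Hence we can cover $C$ by finitely many cubes $U_l$ such that the groups $\cD(U_l)$ are admissible for all these coordinates. Let $\beta_l$ be smooth functions, compactly supported in $U_l$, whose sum is $1$ on $C$.

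Let $g\in\cG(C)$. Write $g-\id$ as the sum of the terms $\beta_l\,(g-\id)_i\,\mathbf e_i$, where $\mathbf e_i$ runs over the horizontal coordinate vectors, and add these terms to the identity one at a time. If $\|g-\id\|_{C^1}$ is smaller than a fixed constant, all the partial sums are diffeomorphisms. Two consecutive ones differ by composition with a map that changes one coordinate and is supported in one $U_l$. Such maps $g$ therefore form an admissible set.

For an arbitrary $g\in\cG(C)$, put $g_s=\id+s(g-\id)$. The maps $g_{s'}g_s^{-1}$ are supported in $C$ and are $O(|s'-s|)$-close to the identity in $C^1$, uniformly in $g$. Thus $g$ is a product of a bounded number of maps of the previous kind.
\end{proof}

\section{Averaging across thin layers}\label{sec:layers}

In this section, $\lambda$ is a polynomial having $0$ as a regular value, and we consider smooth vector fields $W$ with $Wt=\lambda$. Such a field is tangent to the hyperplanes $t=\mathrm{const}$ exactly along $\{\lambda=0\}$.

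Suppose that $g$ is a horizontal diffeomorphism with $\lambda\circ g=u\lambda$ for a smooth positive function $u$. We then put
\[
g^\sharp W=u^{-1}g^*W,
\]
so that $(g^\sharp W)t=\lambda$. This applies to every $g\in\cG(C)$ with $C\subset\{\lambda\neq0\}$.

As in the method of averaging, we treat $t$ both as a slow variable and as a fast one. For a family $B(\tau,x)$ depending on $\tau\in\R$, let $B^\Delta(x)=B(t,x)$, where $t$ is the first coordinate of $x$.

\begin{lemma}\label{lem:identity}
Let $Y(\tau,x)$ be a smooth horizontal field divisible by $\lambda^k$, $k\geq1$. Suppose that its flow $G_\tau$, starting from $G_{-\infty}=\id$, is a smooth family of diffeomorphisms. Then $G_\tau^\sharp W$ is defined, and $G_\tau^\sharp W-W$ is horizontal and divisible by $\lambda^{k-1}$. Moreover, $\Psi(x)=G_t(x)$ is a horizontal diffeomorphism, and
\[
\Psi^*(W+\lambda Y^\Delta)\quad\text{is a positive multiple of}\quad(G_\tau^\sharp W)^\Delta.
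\]
\end{lemma}
\begin{proof}
We have $\lambda\circ G_\tau=u_\tau\lambda$, where
\[
u_\tau=\exp\int_{-\infty}^\tau\frac{Y_\sigma\lambda}{\lambda}\circ G_\sigma\,d\sigma.
\]
Hence $G_\tau-\id$ is divisible by $\lambda^k$, while $DG_\tau-I$ and $u_\tau-1$ are divisible by $\lambda^{k-1}$. This proves the first assertions. The map $\Psi$ restricts to a diffeomorphism of each hyperplane $t=\mathrm{const}$, so it is a diffeomorphism.

Let $v=(G_\tau^*W)(x)$, evaluated at $\tau=t$. Since $G_\tau$ is horizontal, $dt(v)=\lambda(\Psi(x))$. Therefore
\[
D\Psi(x)v=DG_t(x)v+dt(v)\,Y(t,\Psi(x))=(W+\lambda Y^\Delta)(\Psi(x)).
\]
Thus $\Psi^*(W+\lambda Y^\Delta)=(G_\tau^*W)^\Delta$, and the last assertion follows.
\end{proof}

The next lemma is an averaging theorem in which the frequency $\lambda$ is allowed to vanish. Each averaging step gains one derivative in the fast variable, at the cost of two powers of $\lambda$.

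\begin{lemma}\label{lem:averaging}
For each $r\geq1$ there is $N_*$ with the following property. Let $B_\nu(\tau,x)$ be a sequence of smooth horizontal fields, divisible by $\lambda^{2r+2}$ and supported in a common compact subset of $\R\times\R^n$, such that
\[
\int_\R\|B_\nu(\tau,\cdot)\|_{C^{N_*}}\,d\tau\to0.
\]
Then there are diffeomorphisms $\Psi_\nu$, converging uniformly to the identity, and smooth positive functions $\rho_\nu$ such that $\rho_\nu\Psi_\nu^*(W+B_\nu^\Delta)\to W$ in $C^r$.
\end{lemma}
\begin{proof}
Define
\[
\|B\|_{-1,N}=\int_\R\|B(\tau,\cdot)\|_{C^N}\,d\tau,\qquad\|B\|_{j,N}=\max_{0\leq i\leq j}\,\sup_\tau\|\p_\tau^iB(\tau,\cdot)\|_{C^N}\quad(j\geq0).
\]
Put $N_r=r$, $N_{j-1}=N_j+j+2$, and $N_*=N_{-1}$. We perform $r+1$ steps, numbered $j=0,\dots,r$, and omit the index $\nu$.

At the start of step $j$, the field $B$ is divisible by $\lambda^{2(r-j)+2}$ and $\|B\|_{j-1,N_{j-1}}\to0$. Put $Y=B/\lambda$. By \ref{F1}, $\|Y\|_{j-1,N_j+j+1}\to0$. Let $G_\tau$ be the flow of $Y$. Gr\"onwall's inequality gives $\|G-\id\|_{0,N_j+1}\to0$. For $1\leq i\leq j$, the derivative $\p_\tau^iG$ is a polynomial without constant term in the functions $(\p_\tau^a\p_x^\alpha Y)\circ G$ with $a+|\alpha|\leq i-1$. Hence $\|G-\id\|_{j,N_j+1}\to0$.

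Put $B'=G_\tau^\sharp W-W$. By Lemma~\ref{lem:identity}, $B'$ is horizontal and divisible by $\lambda^{2(r-j)}$, and $W+B'^{\,\Delta}$ is a positive multiple of $\Psi^*(W+B^\Delta)$. Here $\Psi\to\id$ uniformly. By \ref{F1} again, $\|B'\|_{j,N_j}\to0$. The support of $B'$ in $x$ lies in the same compact set as before. Multiplying $B'$ by a fixed cutoff in $\tau$ restores compact support without changing $B'^{\,\Delta}$. This completes step $j$.

After step $r$ we have $\|B\|_{r,r}\to0$, and hence $B^\Delta\to0$ in $C^r$.
\end{proof}

We can now construct the polynomial vector fields.

\begin{proposition}\label{prop:insert}
Let $X_0$ be a polynomial vector field such that $0$ is a regular value of $\lambda=X_0t$. Let $C\subset\{\lambda\neq0\}$ be compact, and let $\ell>0$ and $r\geq1$. There is $m$ with the following property. If $W$ is a smooth vector field, and for each $j\in\Z$ there is $g_j\in\cG(C)$ such that
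\[
W=g_j^\sharp X_0\quad\text{on the slab }|t-j\ell|\leq\ell,
\]
then $W$ lies in the $C^r$-closure of $\cP_m$.
\end{proposition}
\begin{proof}
We may take $g_j=\id$ when the slab misses $C$. The number of remaining indices depends only on $C$ and $\ell$. Put $\widehat G_\tau=g_j$ for $|\tau-j\ell|<\ell/2$. Then
\begin{equation}\label{eq:near}
W(x)=(\widehat G_\tau^\sharp X_0)(x)\quad\text{whenever }|t-\tau|\leq\ell/2.
\end{equation}

Take $k=2r+3$ and $N=N_*+1$. By Proposition~\ref{prop:local}, each of the jumps $g_jg_{j-1}^{-1}$ is a $C^N$-limit of weighted words of bounded complexity. Choose such words, and list all their letters as $Y_1,\dots,Y_L$ in the order in which they act. The number $L$ and the degrees of the letters are bounded independently of $W$ and of the accuracy. Choose $\tau_1<\dots<\tau_L$ so that the positions of the letters of the $j$-th jump lie within a small distance $\delta$ of $(j-\frac12)\ell$. For $\eta>0$, define
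\[
Y(\tau,x)=\sum_{i=1}^L\frac1\eta\,Y_i\Big(\frac{\tau-\tau_i}{\eta},x\Big),\qquad X=X_0+\lambda Y^\Delta.
\]
The field $X$ is rational of bounded degree. Multiplying it by its positive denominator gives a polynomial field of degree at most $m$, where $m$ depends only on $X_0$, $C$, $\ell$ and $r$. Let $G_\tau$ be the flow of $Y$. By Lemma~\ref{lem:identity},
\begin{equation}\label{eq:inPm}
(G_\tau^\sharp X_0)^\Delta\in\cP_m.
\end{equation}

Let $\eta\to0^+$ with everything else fixed. The integral in $\tau$ of $\sup_x|Y|$ stays bounded, and so does the integral of the $C^N$ norm of $Y$ on any compact set. By Gr\"onwall's inequality, the maps $G_\tau$ and their inverses are bounded in $C^N$ on compact sets, uniformly in $\tau$ and $\eta$. On an interval whose closure contains $\tau_i$ and no other $\tau_{i'}$, the terms with $i'\neq i$ have integral $O(\eta)$. Hence, for $\tau_i<\tau<\tau_{i+1}$, the map $G_\tau$ converges in $C^N$ to the composition of the flows of $Y_1,\dots,Y_i$.

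Choose first the words, then $\delta$, and then $\eta$. By dominated convergence and \ref{F1}, we obtain a sequence of flows $G_{\nu,\tau}$ satisfying \eqref{eq:inPm} such that
\begin{equation}\label{eq:L1}
\int_I\big\|G_{\nu,\tau}^\sharp X_0-\widehat G_\tau^\sharp X_0\big\|_{C^{N_*}(\mathcal K)}\,d\tau\to0
\end{equation}
for every bounded interval $I$ and every compact set $\mathcal K$.

Given a compact set $K$, let $\beta(x)$ be a compactly supported cutoff equal to $1$ near $K$. Let $\beta_0$ be a cutoff supported in $(-\ell/2,\ell/2)$ with $\beta_0(0)=1$. Put
\[
B_\nu(\tau,x)=\beta(x)\,\beta_0(\tau-t)\,\big(G_{\nu,\tau}^\sharp X_0-W\big)(x).
\]
We have $Wt=\lambda$, and $W=X_0$ near $\{\lambda=0\}$. By Lemma~\ref{lem:identity}, $B_\nu$ is therefore horizontal and divisible by $\lambda^{2r+2}$. By \eqref{eq:near} and \eqref{eq:L1}, Lemma~\ref{lem:averaging} applies, and $\rho_\nu\Psi_\nu^*(W+B_\nu^\Delta)\to W$ in $C^r$.

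Where $\beta=1$, the field $W+B_\nu^\Delta$ coincides with the element \eqref{eq:inPm} of $\cP_m$. For large $\nu$, the map $\Psi_\nu$ takes a neighborhood of $K$ into this region. Hence $W$ is a limit in $C^r(K)$ of elements of $\cP_m$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:proofA}

The proof has three steps. First, the difference between a smooth field and a nearby polynomial one is pushed along the orbits, away from the points of tangency with the hyperplanes. Next, it is expressed by horizontal diffeomorphisms on thin slabs, so that Proposition~\ref{prop:insert} applies. Finally, we choose suitable coordinates and deal with the equilibria.

\subsection{The setting}
Let $W_0$ be a smooth vector field, let $O=\{W_0t\neq0\}$, and let $C$ be a compact set satisfying the following hypothesis:
\begin{enumerate}[label=$(H)$]
\item\label{H} the forward $W_0$-orbit of every point of $C$ meets $O$.
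\end{enumerate}

\begin{proposition}\label{prop:relative}
Under hypothesis \ref{H}, there is a $C^1$-neighborhood $\mathcal V$ of $W_0$ with the following property. Let $X_0\in\mathcal V$ be polynomial, with $0$ a regular value of $X_0t$, and let $r\geq1$. Then there is $m$ such that every smooth $W\in\mathcal V$ that equals $X_0$ outside $C$ lies in the $C^r$-closure of $\cP_m$.
\end{proposition}

The proof uses two lemmas. In both of them, all vector fields are smooth.

\subsection{Moving the perturbation away from the tangencies}

\begin{lemma}\label{lem:sweep}
There is a compact set $C'\subset O$ with the following property. Let $X_\nu$ and $W_\nu$ converge to $W_0$ in $C^1$ and coincide outside $C$. Then, for large $\nu$, there are compactly supported diffeomorphisms $\psi_\nu$ such that $W_\nu'=(\psi_\nu)_*W_\nu$ converges to $W_0$ in $C^1$ and equals $X_\nu$ outside $C'$.
\end{lemma}
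\begin{proof}
Let $x\in C\setminus O$. By \ref{H}, an embedded orbit segment of some duration $T>0$ leads from $x$ into $O$. Take a flow box around it, with coordinates $(s,\zeta)\in(-2a,T+2a)\times D$ in which $W_0=\p_s$ and $x=(0,0)$. Choose $a<T$ and a ball $D'\Subset D$ centered at $0$, so small that
\[
E=[T,T+a]\times\overline{D'}\subset O.
\]
Let $\beta$ be a cutoff supported in $(-a,a)\times D'$ and equal to $1$ near $x$.

Let $V\to W_0$ in $C^1$, and put $\widetilde V=V-\beta(V-X)$; we omit the index $\nu$. Let $\Theta_V(s,\zeta)$ be the point reached from $(-a,\zeta)$ by the flow of $V$ after time $s+a$, and define $\Theta_{\widetilde V}$ likewise. On any compact part of the box, the map $\vartheta=\Theta_{\widetilde V}\circ\Theta_V^{-1}$ is defined for large $\nu$ and converges to the identity in $C^1$. It satisfies $D\vartheta\,V=\widetilde V\circ\vartheta$, and it is the identity where $s\leq-a$ or $\zeta\notin D'$.

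Let $\kappa(s)$ be a cutoff equal to $1$ for $s\leq T+a/3$ and to $0$ for $s\geq T+2a/3$. Then $\psi=\id+\kappa(\vartheta-\id)$ extends by the identity to a diffeomorphism of $\R^n$, and $\psi\to\id$ in $C^1$. The formula
\[
D\psi\,V=V+\kappa\,(\widetilde V\circ\vartheta-V)+(V\kappa)(\vartheta-\id)
\]
involves no derivative of $\vartheta$. Hence $\psi_*V=(D\psi\,V)\circ\psi^{-1}\to W_0$ in $C^1$. Outside $E$ we have $\psi_*V=\widetilde V$, that is,
\[
\psi_*V-X=(1-\beta)(V-X).
\]

Choose finitely many such boxes, with data $\beta_i$ and $E_i$, so that the interiors of the sets $\{\beta_i=1\}$ cover $C\setminus O$. Apply the construction to each box in turn, starting from $V=W_\nu$. Outside $\bigcup E_i$, the final field satisfies
\[
W_\nu'-X_\nu=(W_\nu-X_\nu)\prod_i(1-\beta_i).
\]
We may thus take $C'=\bigcup E_i\cup\big(C\setminus\bigcup\operatorname{int}\{\beta_i=1\}\big)$.
\end{proof}

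\subsection{Slicing}

\begin{lemma}\label{lem:slice}
Let $C'\subset O$ be compact. There are a compact set $C''\subset O$ and $\ell>0$ with the following property. Let $X_\nu$ and $W_\nu'$ converge to $W_0$ in $C^1$ and coincide outside $C'$. Then, for large $\nu$ and every $j\in\Z$, there is $g_j\in\cG(C'')$ such that $g_j^*X_\nu$ is a positive multiple of $W_\nu'$ on the slab $|t-j\ell|\leq\ell$.
\end{lemma}
\begin{proof}
Choose $\varrho>0$ so that the closed $3\varrho$-neighborhood of $C'$ lies in $O$, and let $C''$ be the closed $2\varrho$-neighborhood. On the larger neighborhood, and for large $\nu$, the orbits of both fields can be parametrized by $t$. The resulting equations for $dy/dt$ converge in $C^1$ to the one given by $W_0$. Choose $\ell$ so that their solutions move by less than $\varrho/4$ over $t$-intervals of length $2\ell$.

For $x\in C''$ with $|t-j\ell|\leq2\ell$, follow $W_\nu'$ from $x$ to the hyperplane $t=j\ell$. Then follow $X_\nu$ back to the original value of $t$, and call the resulting point $\vartheta(x)$. If $x$ is at distance at least $\varrho$ from $C'$, then $\vartheta(x)=x$. Hence $\vartheta$ extends by the identity to the whole slab $|t-j\ell|\leq2\ell$. It is horizontal, takes oriented orbits of $W_\nu'$ to oriented orbits of $X_\nu$, and converges to the identity in $C^1$.

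We take $g_j=\id+\kappa(t-j\ell)(\vartheta-\id)$, where $\kappa$ is a cutoff supported in $(-2\ell,2\ell)$ and equal to $1$ near $[-\ell,\ell]$. Only finitely many of these maps differ from the identity, so all of them lie in $\cG(C'')$ for large $\nu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:relative}]
The $C^1$ topology is metrizable. Hence there is a neighborhood $\mathcal V$ of $W_0$ such that the conclusions of Lemmas~\ref{lem:sweep} and~\ref{lem:slice} hold for all pairs $X_0,W\in\mathcal V$ that coincide outside $C$. We may also assume that $\lambda=X_0t$ and $W't$ are nonzero and of the same sign at each point of $C''$. The set $C''$ and the number $\ell$ do not depend on the pair.

Let $W''$ equal $(\lambda/W't)\,W'$ on $C''$ and $W'$ elsewhere. This is a smooth positive multiple of $W'$, and $W''t=\lambda$. Hence $W''=g_j^\sharp X_0$ on each slab. By Proposition~\ref{prop:insert}, $W''$ lies in the $C^r$-closure of $\cP_m$, with $m$ independent of $W$. This closure is invariant under $Z\mapsto\rho\,\Phi^*Z$, so it contains $W$.
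\end{proof}

\subsection{Choosing the coordinates and finishing the proof}
Let $W$ and $K$ be as in Theorem~\ref{thm:A}. At points where $W\neq0$, the equations
\[
Wf=W^2f=\dots=W^{n+1}f=0
\]
impose $n+1$ independent conditions on the jet of a function $f$. By Thom's transversality theorem, there is a function $t$, arbitrarily close to $x_1$ in the Whitney topology, for which they hold at no such point. Then $(t,x_2,\dots,x_n)$ is a global system of coordinates. The statement of the theorem is invariant under orientation-preserving diffeomorphisms, so we may work in these coordinates.

Now $Wt$ does not vanish identically on any nonconstant orbit segment. Thus \ref{H} holds for $W_0=W$ and every compact set $C$ without equilibria.

\begin{proof}[Proof of Theorem \ref{thm:A}$(i)$]
Let $\beta$ be a cutoff equal to $1$ near $K$, whose support $C$ is compact and contains no equilibria. Let $\mathcal V$ be given by Proposition~\ref{prop:relative}. Choose a polynomial field $X_0$ close to $W$ in $C^1$. By Sard's theorem, after adding a small constant multiple of $\p_t$, we may assume that $0$ is a regular value of $X_0t$.

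If $X_0$ is close enough to $W$, then $X_0\in\mathcal V$ and $X_0+\beta(\widetilde W-X_0)\in\mathcal V$ for all $\widetilde W$ in some $C^1$-neighborhood $\mathcal U$ of $W$. The latter field equals $X_0$ outside $C$ and equals $\widetilde W$ near $K$. Proposition~\ref{prop:relative} gives \eqref{eq:main}.
\end{proof}

For the second part we use Sternberg's linearization theorem with a parameter.

\begin{theorem}[\cite{IY91}; see also \cite{Tak71}]\label{thm:linear}
Let $X^\mu$ be a smooth one-parameter family of vector fields, and let $e$ be a nonresonant equilibrium of $X^0$. For every $N$ there is a $C^N$ map $H(\mu,x)$, defined near $(0,e)$, such that each $H(\mu,\cdot)$ is a local diffeomorphism taking $X^\mu$ to a linear vector field.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:A}$(ii)$]
The equilibria $e_1,\dots,e_k$ of $W$ in $K$ are isolated. Choose a cutoff $\beta$, equal to $1$ near $K$, whose compact support contains no other equilibria.

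Choose polynomial fields $X_\nu\to W$ in $C^\infty$ with the same $1$-jets as $W$ at the points $e_i$. Adding small multiples of $\prod_i|x-e_i|^2\,\p_t$, we may assume that $0$ is a regular value of $X_\nu t$. This follows from Sard's theorem away from the $e_i$, and from the invertibility of $DW(e_i)$ at the $e_i$. Passing to a rapidly convergent subsequence and interpolating with cutoffs in $\mu$, we get a smooth family $X^\mu$ with $X^0=W$ and $X^{1/\nu}=X_\nu$. All its members have the same $1$-jets at the $e_i$.

Apply Theorem~\ref{thm:linear} at each $e_i$ with $N=r+3$, and normalize the charts so that their derivative at $e_i$ is the identity. They then take all the $X^\mu$ to the same linear field. Compose the chart for $\mu=1/\nu$ with the inverse of the chart for $\mu=0$, and cut off. We obtain compactly supported $C^{r+2}$ diffeomorphisms $h_\nu$ of $\R^n$, converging to the identity in $C^{r+2}$, such that $h_\nu^*W=X_\nu$ on fixed open balls $B_i\ni e_i$.

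The fields $\widehat W_\nu=X_\nu+\beta\,(h_\nu^*W-X_\nu)$ converge to $W$ in $C^1$. They differ from $X_\nu$ only on $\operatorname{supp}\beta\setminus\bigcup B_i$. Let $C$ be a compact neighborhood of this set without equilibria, and let $\mathcal V$ be an open neighborhood given by Proposition~\ref{prop:relative}. Fix $\nu$ so large that $X_\nu,\widehat W_\nu\in\mathcal V$ and $\beta=1$ near $h_\nu^{-1}(K)$.

Mollifying $\widehat W_\nu-X_\nu$ shows that $\widehat W_\nu$ is a $C^r$-limit of smooth fields in $\mathcal V$ that equal $X_\nu$ outside $C$. Hence $\widehat W_\nu$ lies in the $C^r$-closure of some $\cP_m$. Pulling back by smooth diffeomorphisms that converge to $h_\nu^{-1}$ in $C^{r+1}$, we conclude that $W$ is a limit in $C^r(K)$ of elements of $\cP_m$.
\end{proof}

\section{Proof of Theorems \ref{thm:B} and \ref{thm:C}}\label{sec:proofBC}

\subsection{Proof of Theorem \ref{thm:B}}
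Apply Theorem~\ref{thm:A}$(i)$ to $K=\cc^1\times\mathbb B$ and to the linear rotation field $W=\p_\theta$, which has no equilibria in $K$. This gives $\mathcal U$ and $m(n,r)$. After $F$ is cut off outside a neighborhood of $K$, system \eqref{eq:standard} belongs to $\mathcal U$ for all small $\e$. The first assertion follows.

For the second, take $F=f$ and $\e>0$. The manifolds $\cc^1\times M_i$ are attracting and $r_H$-normally hyperbolic for \eqref{eq:standard}. By Theorem~\ref{thm:fenichel}, they persist for some $\rho\,\Phi^*X\in\cP_{m(n,1)}$ that is close to \eqref{eq:standard} in $C^1(K)$. The images under $\Phi$ of the perturbed manifolds are the required invariant manifolds of $X$.\qed

\subsection{Flows with subexponential derivatives}
A $C^1$-small perturbation can only create weak normal contraction. To prove Theorem~\ref{thm:C}$(ii)$, we therefore need a flow on $M$ whose tangential dynamics is dominated by any positive normal rate. It is provided by Wilson's plug construction \cite{Wil66}, which we recall in the form required.

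\begin{lemma}\label{lem:wilson}
Every closed connected manifold $M$ of dimension $d\geq1$ with $\chi(M)=0$ carries a smooth vector field $V$ without equilibria whose flow satisfies
\[
\sup_{x\in M}\,\log\|D\phi^s(x)\|=o(|s|)\quad\text{as }s\to\pm\infty.
\]
\end{lemma}
\begin{proof}
If $d\leq2$, then $M$ is a circle, a torus or a Klein bottle, and we take a nonzero parallel field for a flat metric.

Let $d\geq3$, and let $V_0$ be a vector field without equilibria. As in Section~\ref{sec:proofA}, choose a function $f$ that is not constant on any orbit segment. Every forward orbit then crosses some level set of $f$ transversally. Near the crossing point, that level set contains a copy of $\cc^1\times D^{d-2}$ transversal to $V_0$, with coordinates $(\theta,\xi)$, $|\xi|\leq1$, in which the crossing point has $\xi=0$. By compactness, there are finitely many such transversals such that every forward orbit meets one of them at a point with $|\xi|<\frac12$.

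Slide the transversals slightly along the flow into distinct level sets of $f$, so that they become disjoint. Thicken them to disjoint flow boxes $[-2c,2c]\times\cc^1\times D^{d-2}$ in which $V_0=\p_s$. In each box, replace $V_0$ by
\[
V=a(s,\xi)\,\p_s+b(s,\xi)\,\p_\theta,
\]
with the following properties:
\begin{itemize}
\item $a\geq0$ is even in $s$, and $b$ is odd in $s$;
\item $a=1$ and $b=0$ near the boundary of the box;
\item $a$ vanishes exactly on $Z=\{|s|=c,\ |\xi|\leq\frac12\}$, and $b=\pm1$ near $Z$.
\end{itemize}
Then $V$ has no equilibria. An orbit that enters a box with $|\xi|>\frac12$ leaves it with the same $(\theta,\xi)$, by symmetry. An orbit that enters with $|\xi|\leq\frac12$ converges to $Z$, and so does any orbit that never leaves the box. Hence every forward orbit converges to the union of the sets $Z$, and this union supports all invariant probability measures.

Take a metric that is flat in the coordinates of the boxes. Then $\nabla V=0$ on each $Z$. The time averages of the continuous function $\|\nabla V\|$ therefore tend to zero uniformly, in both time directions. These averages bound $|s|^{-1}\log\|D\phi^s\|$ from above. Applying this bound also to the inverse maps gives the lemma.
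\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
\emph{Part $(ii)$.} Since $M$ has a nowhere vanishing normal field, a tubular neighborhood of $M$ can be identified with $E\times\R$, where $E$ is a Euclidean vector bundle over $M$, of rank zero if $M$ is a hypersurface. Let $h$ be the coordinate on $\R$.

Take $V$ from Lemma~\ref{lem:wilson}, and let $\widetilde V$ be its horizontal lift to $E$ for a metric connection. Let $R$ be the radial field of the fibers of $E$. On $E\times\R$, put
\[
W=\widetilde V-R,\qquad W_k=W+k^{-2}\sin(kh)\,\p_h.
\]
Let $K$ be a compact neighborhood of $M\times[-1,1]$. Extend these fields to $\R^n$ by a fixed cutoff equal to $1$ near $K$. The field $W$ projects to $V$, so it has no equilibria in $K$. Apply Theorem~\ref{thm:A}$(i)$ with $r=1$, obtaining $\mathcal U$ and a degree $m_0$ that depends only on $M$.

Since $W_k\to W$ in $C^1$, we have $W_k\in\mathcal U$ for large $k$. The manifolds $M\times\{h\}$ with $|h|\leq1$ and $kh\in\pi+2\pi\Z$ are invariant under $W_k$ and isotopic to $M$. Their number tends to infinity with $k$. Each of them has normal contraction rate at least $1/k$, while its tangential derivatives grow subexponentially. They are thus attracting and $r_H$-normally hyperbolic for every $r_H$.

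For fixed $k$ and $r_H$, Theorem~\ref{thm:fenichel} shows that all of them persist for some element of $\cP_{m_0}$ that is close to $W_k$ in $C^1(K)$. Hence $\cN^M_{r_H}(m_0)=\infty$.

\emph{Part $(i)$.} By the Poincar\'e--Hopf theorem, every invariant manifold isotopic to $M$ contains an equilibrium. If the manifold is attracting, then all equilibria near it belong to it. It therefore contains a connected component of the zero set of the vector field. By Milnor's bound \cite{Mil64}, the common zero set of polynomials of degree at most $m$ in $\R^n$ has at most $m(2m-1)^{n-1}$ components. This proves the upper bound.

For the lower bound we use replication, as in \cite{CL95,NP25}. We may assume that $M\subset(-1,1)^n$. The manifold $M$ is attracting and $r_H$-normally hyperbolic for the field $-\nabla\operatorname{dist}(\cdot,M)^2$, defined near $M$. By Weierstrass's theorem and Theorem~\ref{thm:fenichel}, some polynomial field $X_1$, of degree $m_1$ say, has an attracting $r_H$-normally hyperbolic copy of $M$ in $(-1,1)^n$.

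Let $P_k$ be the $k$-th Chebyshev polynomial, and let $\Pi(x)=(P_k(x_1),\dots,P_k(x_n))$. There are $k^n$ disjoint open boxes that $\Pi$ maps diffeomorphically onto $(-1,1)^n$, and $\det D\Pi>0$ on at least half of them. The field $(\det D\Pi)\,\Pi^*X_1$ is polynomial of degree at most $k(m_1+n)$. It has an attracting $r_H$-normally hyperbolic manifold isotopic to $M$ in each box where $\det D\Pi>0$. Hence
\[
\cN^M_{r_H}\big(k(m_1+n)\big)\geq k^n/2,
\]
which proves the lower bound.\qed

\end{document}
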